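\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

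\title[Divergence of spherical Fourier sums]
{Divergence of spherical Fourier sums in non-commutative $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luzin's problem in several variables asks whether the spherical partial sums of an $L^2$ Fourier series converge almost everywhere. We show that its non-commutative version has a negative answer in every dimension $d\geq3$. There is a continuous function on $\T^d$, with values in the hyperfinite $\mathrm{II}_1$ factor, whose spherical partial sums are unbounded under every non-zero projection. The same happens on every irrational quantum torus of dimension $d\geq 3$, and for the dilates of any smooth star-shaped body. The proof combines Besicovitch sets with matrices that come from port-based teleportation.
\end{abstract}

\maketitle

\section{Introduction}

The pseudo-localisation principle of Parcet \cite{Parcet}, which Hyt\"onen \cite{Hytonen} extended to $L^p$, was made for proving weak type estimates for singular integrals of operator-valued functions. It belongs to a programme of carrying Fourier analysis over to von Neumann algebras, and a central aim of that programme is the pointwise convergence of Fourier series. The appropriate notion goes back to Lance \cite{Lance} and is modelled on Egorov's theorem: $f_R\to f$ \emph{bilaterally almost uniformly} if there are projections $p$, with complements of arbitrarily small trace, such that $\|p(f_R-f)p\|\to0$.

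Much of the classical theory is now known to survive. Chen, Xu and Yin \cite{CXY} proved on quantum tori that the Bochner--Riesz means of any positive order of an element of $L^2$ converge in this sense. Lai obtained the sharp $L^p$ bounds for these means in two dimensions \cite{Lai:2d}, and the weak type $(1,1)$ bound at the critical index \cite{Lai:weak}. Hong, Wang and Wang \cite{HWW} treated general summation methods on groups, including partial sums along suitably chosen sequences of sets. This leaves the means of order zero,
\begin{equation}\label{eq:spherical}
  S_Rf(x)=\sum_{|m|\leq R}\hat f(m)e^{2\pi i m\cdot x},\qquad x\in\T^d.
\end{equation}

For scalar functions and $d=1$, the almost everywhere convergence of \eqref{eq:spherical} on $L^2$ is Carleson's theorem \cite{Carleson}. For $d\geq2$ it is a long-standing open problem, and by Fefferman's theorem on the ball multiplier \cite{Fefferman:ball}, $L^2$ is the only $L^p$ space on which the maximal operator could be bounded. Convergence does hold under a logarithmic smoothness assumption, by the Rademacher--Menshov theorem, and that theorem remains true in von Neumann algebras \cite{DefantJunge}.

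In this paper the non-commutative problem is settled in the negative for all $d\geq3$. We construct an operator-valued function $f$ with
\begin{equation*}
  \sup_{R>0}\|p(S_Rf)p\|=\infty\qquad\text{for every projection }p\neq0,
\end{equation*}
which is the counterpart of unbounded divergence almost everywhere. The function is continuous, so it belongs to all the non-commutative $L^p$ spaces. The closest negative results that we know of change either the summation method or the geometry. They are Fefferman's example for unrestricted rectangular sums \cite{Fefferman:div}, and the recent examples for eigenfunction expansions of specially constructed Riemannian metrics \cite{manifolds}. Here both are the classical ones, and only the coefficients change. The scalar problem is not decided, and we make no claim about $d\leq2$. It does follow that a proof of scalar convergence for $d\geq3$, if there is one, must contain a step that fails for matrices.

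The idea is as follows. In one variable $s$, there is a bounded matrix function whose maximal partial sum is large when $s$ lies in a short arc. In a tensor product of many copies, running at very different speeds, one of the copies is in its good arc most of the time. Normally this is of no use, because the faster copies smear out the frequencies. We use two further variables to separate the frequencies of the faster copies \emph{in space}, while leaving the good copy intact. The copies to be separated change with time, and this is arranged by means of Besicovitch sets. One of the new variables separates the rows of the matrix and the other one the columns, so each entry must carry a single frequency. That such a form can be reached is an instance of the instantaneous measurement of non-local observables in quantum information theory \cite{Vaidman,BeigiKonig}. No knowledge of that subject will be assumed.

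\section{The set-up and the main result}

We write $\T=\R/\Z$ and $e(s)=e^{2\pi is}$. A \emph{gauge} is a function $\gamma$ on $\R^d$ which is positively homogeneous of degree one, and positive and $C^2$ away from the origin. The main example is $\gamma(\xi)=|\xi|$. From now on,
\begin{equation*}
  S_Rf(x):=\sum_{m\in\Z^d,\ \gamma(m)\leq R}\hat f(m)e(m\cdot x).
\end{equation*}

A \emph{tracial algebra} $(\cN,\tau)$ is a von Neumann algebra with a faithful normal tracial state. The operator norm is $\|\cdot\|$, and $\|g\|_q:=\tau(|g|^q)^{1/q}$. The matrix algebras $M_D$ and the hyperfinite $\mathrm{II}_1$ factor $\cR$ carry their normalised traces. The ordinary trace is denoted by $\Tr$. For a rectangular matrix we put $\|F\|_{\HS}^2:=\Tr F^*F$, and for a matrix function $\|F\|_{\HS}^2:=\int\Tr F^*F$. Partial isometries $v_r$ are called \emph{orthogonal} if $\sum v_rv_r^*\leq1$ and $\sum v_r^*v_r\leq1$. The constants implicit in $\lesssim$ are absolute.

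\begin{theorem}\label{thm:main}
Let $d\geq3$, and let $\gamma$ be a gauge on $\R^d$. There is a norm-continuous function $f:\T^d\to\cR$ such that
\begin{equation}\label{eq:main}
  \sup_{R>0}\|p(S_Rf)p\|=\infty
\end{equation}
for every non-zero projection $p\in L^\infty(\T^d)\,\overline\otimes\,\cR$.
\end{theorem}

In particular, $S_Rf$ does not converge bilaterally almost uniformly, and the family $(S_R)$ satisfies no non-commutative maximal inequality of strong or weak type $(2,2)$. The version for quantum tori is Corollary~\ref{cor:torus}. Both results come from a statement about finite matrices, for which we need a stable way of saying that a maximal function is large.

\begin{definition}
A finite family $(g_r)$ in a tracial algebra is \emph{$(A,C,\eps)$-large} if the algebra contains elements $h_r$, invertible elements $X,Y$, and orthogonal partial isometries $v_r$ such that
\begin{gather*}
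  \sum_r\|g_r-Xh_rY\|_2^2\leq\eps,\qquad
  \|h_r\|\leq CA,\qquad \re\sum_r\tau(v_r^*h_r)\geq A,\\
  \|X^{-1}\|,\|Y^{-1}\|\leq1,\qquad \|X\|_4,\|Y\|_4\leq C.
\end{gather*}
\end{definition}

\begin{proposition}\label{prop:finite}
Let $d$ and $\gamma$ be as above. There is an absolute constant $C$ such that, for arbitrarily large $A$ and every $\eps>0$, one can find $D\geq2$, a trigonometric polynomial $g:\T^d\to M_D$ with $\|g\|\leq1$, and radii $0<R_0<\dots<R_N$ for which
\begin{equation*}
  (S_{R_r}g-S_{R_0}g)_{r=1}^N
\end{equation*}
is $(A,C,\eps)$-large in $L^\infty(\T^d;M_D)$.
\end{proposition}

\section{Reduction to a directional problem}

In this section we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:finite}, and then reduce the proposition to a question about directional multipliers on $\R^3$.

\begin{lemma}\label{lem:projection}
For each $C\geq1$ there is $c>0$ with the following property. Let $(g_r)$ be $(A,C,\eps)$-large in a unital subalgebra $\cN_0$ of a tracial algebra $\cN$. Let $p_0\in\cN$ be a projection which commutes with $\cN_0$ and satisfies $\tau(p_0g)=\tau(p_0)\tau(g)$ for all $g\in\cN_0$. Then every projection $p\in\cN$ with $\|p-p_0\|_2^2+\eps\leq c\,\tau(p_0)^4$ satisfies
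\begin{equation*}
  B:=\max_r\|pg_rp\|\geq\tfrac12A\tau(p_0)-1.
\end{equation*}
\end{lemma}

\begin{proof}
Let $p'$ be the infimum of $p$ and the projections $1_{[0,1]}(|g_r-Xh_rY|)$. Then $\tau(p-p')\leq\eps$ and $\|p'Xh_rYp'\|\leq B+1$. Hence $P:=X^{-1}p'X$ and $Q:=Yp'Y^{-1}$ satisfy $\|Ph_rQ\|\leq B+1$. As $p_0$ commutes with $X$ and $Y$, H\"older's inequality gives
\begin{equation*}
  \|P-p_0\|_2,\ \|Q-p_0\|_2\leq C\|p'-p_0\|_4\leq C\|p'-p_0\|_2^{1/2}
  \leq C(2c)^{1/4}\tau(p_0)=:\delta.
\end{equation*}
For any $a,b\in\cN$, the orthogonality of the $v_r$ implies
\begin{equation*}
  \sum_r|\tau(v_r^*ah_rb)|\leq CA\sum_r\|v_r^*a\|_2\|bv_r^*v_r\|_2\leq CA\|a\|_2\|b\|_2.
\end{equation*}
Expanding $P$ and $Q$ around $p_0$, we find that
\begin{equation*}
  B+1\geq\re\sum_r\tau(v_r^*Ph_rQ)\geq A\tau(p_0)-CA(2\delta+\delta^2).
\end{equation*}
This gives the claim when $c$ is small.
\end{proof}

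\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:finite}]
Let $g_\nu:\T^d\to M_{D_\nu}$ and $R^\nu_r$ be given by the proposition with $A\geq4^\nu$ and $\eps=1/\nu$. Realise $\cR$ as $\bigotimes_\nu M_{D_\nu}$, and set
\begin{equation*}
  f(x):=\sum_{\nu\geq1}2^{-\nu}g_\nu(q_\nu x).
\end{equation*}
Here $q_\nu$ is a multiple of $\nu!$. These numbers grow so fast that there are pairwise disjoint intervals, the $\nu$th of which contains the radii $q_\nu R_r^\nu$ and the values of $\gamma$ at the non-zero frequencies of $g_\nu(q_\nu\,\cdot)$. The operators $S_{q_\nu R_r^\nu}-S_{q_\nu R_0^\nu}$ then annihilate all terms of $f$ except the $\nu$th.

Let $p\neq0$. For some $\mu$ there is a projection $p_0$, constant on the cubes of the grid of mesh $1/\mu!$ and with values in the first $\mu$ tensor factors, such that $\|p-p_0\|_2^2<c\,\tau(p_0)^4$. For all large $\nu$, Lemma~\ref{lem:projection} applies to $\cN_0=\{g(q_\nu\,\cdot):g\in L^\infty(\T^d;M_{D_\nu})\}$, and it gives
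\begin{equation*}
  2\sup_R\|p(S_Rf)p\|\geq2^{-\nu}\big(\tfrac12 4^\nu\tau(p_0)-1\big)\to\infty.\qedhere
\end{equation*}
\end{proof}

Our construction will first produce functions of small support and small rank. The parameter $\kappa$ in the next definition measures this size.

\begin{definition}\label{def:example}
Let $\Pi_1,\dots,\Pi_N$ act on the square-integrable matrix functions of a fixed rectangular size, defined on a torus or a Euclidean space. An \emph{$(A,C,\eps)$-example} for $(\Pi_r)$ consists of a number $\kappa>0$, bounded compactly supported matrix functions $F,h_r,v_r$, and bounded scalar functions $a\geq1$ and $\mathsf r\geq0$, such that:
\begin{itemize}
\item[(E1)] At each point, $\|F\|\leq C$, $\|h_r\|\leq CA$, and the $v_r$ are orthogonal partial isometries.
\item[(E2)] At each point, the ranges of $F$ and of all $h_r$ and $v_r$ together span a space of dimension at most $\mathsf r$, and the same holds for their adjoints. Moreover, $\int a^2\mathsf r\leq C\kappa$.
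\item[(E3)] $\re\sum_r\int\Tr(v_r^*h_r)\geq A\kappa/C$.
\item[(E4)] $\sum_r\|\Pi_rF-ah_r\|_{\HS}^2\leq\eps\kappa$.
\end{itemize}
\end{definition}

The smallness of $\kappa$ is removed by random translations, as in Stein's theorem \cite{Stein}, followed by a random compression of the matrices.

\begin{lemma}\label{lem:fill}
Suppose that the operators $\Pi_r=S_{R_r}-S_{R_0}$ on $\T^d$ have an $(A,C,\eps)$-example, where $C\geq1$. Then there are $D\geq2$ and a trigonometric polynomial $g:\T^d\to M_D$ with $\|g\|\leq1$ such that $(\Pi_rg)$ is $(A/C',C',\eps)$-large, where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
Take independent uniform points $x_1,\dots,x_k\in\T^d$, and write $\Phi^\oplus(x):=\bigoplus_i\Phi(x+x_i)$ for any matrix function $\Phi$. Let $D:=\lceil32C\kappa k\rceil$. Let $\Gamma,\Gamma'$ be matrices with $D$ rows and independent $N(0,1/D)$ entries, of such sizes that $\Gamma F^\oplus\Gamma'^*$ is defined. We let $k\to\infty$, keeping the example fixed. Recall from \cite[Theorem~II.13]{DavidsonSzarek} that, on a given subspace of dimension $D_1$, the singular values of $\Gamma$ lie within $\sqrt{D_1/D}+t$ of $1$, except with probability $2e^{-Dt^2/2}$. This is stated there for real subspaces. A complex subspace lies in the complexification of a real one of at most twice its dimension, so the statement applies to it with $2D_1$ in place of $D_1$. In particular, every moment of $\|\Gamma\|$ and $\|\Gamma'\|$ is bounded as $k\to\infty$.

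Let $s(x)$ and $s'(x)$ project onto the two spaces in (E2). Let $\Omega$ be the set of those $x$ for which $\Gamma$ on the range of $s^\oplus(x)$, and $\Gamma'$ on the range of $s'^\oplus(x)$, have all their singular values in $[\frac12,2]$. For each $x$, the law of large numbers shows that these ranges have dimension at most $D/16$ with probability tending to one. Hence $\Exp|\Omega^c|\to0$.

On $\Omega$, take polar decompositions
\begin{equation*}
  2\Gamma(a^{1/2}s)^\oplus=XW,\qquad 2\Gamma'(a^{1/2}s')^\oplus=YW',
\end{equation*}
where $W,W'$ are partial isometries with initial projections $s^\oplus,s'^\oplus$. Define the positive matrices $X,Y$ to be the identity on the orthogonal complements of the ranges of $W,W'$. Then $X,Y\geq1$. Put
\begin{equation*}
  g_0:=\Gamma F^\oplus\Gamma'^*,\qquad h_r':=\tfrac14Wh_r^\oplus W'^*,\qquad v_r':=Wv_r^\oplus W'^*,
\end{equation*}
so that $Xh_r'Y=\Gamma(ah_r)^\oplus\Gamma'^*$. Outside $\Omega$, put $X=Y=1$ and $g_0=h_r'=v_r'=0$. Then $\|g_0\|\leq4C$ and $\|h_r'\|\leq CA/4$, while
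\begin{equation*}
  \|X\|_4^4,\ \|Y\|_4^4\leq1+4^4\,\frac kD\int a^2\mathsf r\leq9.
\end{equation*}
By (E3), we have $\re\sum\tau(v_r'^*h_r')\geq A/(256C^2)$ with probability tending to one.

Since $\Exp\|\Gamma Z\Gamma'^*\|_{\HS}^2=\|Z\|_{\HS}^2$ for a fixed matrix $Z$, condition (E4) gives
\begin{equation*}
  \Exp\sum_r\big\|\Pi_r(\Gamma F^\oplus\Gamma'^*)-\Gamma(ah_r)^\oplus\Gamma'^*\big\|_2^2
  \leq\frac kD\,\eps\kappa\leq\frac{\eps}{32}.
\end{equation*}
Restricting $\Gamma F^\oplus\Gamma'^*$ and $\Gamma(ah_r)^\oplus\Gamma'^*$ to $\Omega$ changes them in $L^2$ by $O(\|\Gamma\|\|\Gamma'\||\Omega^c|^{1/2})$, which tends to zero in probability. So for large $k$ some realisation also has $\sum\|\Pi_rg_0-Xh_r'Y\|_2^2<\eps$. Take for $g$ a Fej\'er mean of $g_0/(4C)$ of high order.
\end{proof}

We call $(\Pi_r)_{r=1}^N$ a \emph{directional family} on $\R^3$ if there are real numbers $b_i$ attached to the rows, $b_j'$ attached to the columns, and $\lambda_0<\dots<\lambda_N$, such that $\Pi_r$ acts on the $(i,j)$ entry by the Fourier multiplier
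\begin{equation}\label{eq:directional}
  1_{(\lambda_0,\lambda_r)}(b_i\xi_1+b_j'\xi_2+\xi_3).
\end{equation}
The spatial variables are denoted by $(x_1,x_2,t)$. The next lemma is a two-sided form of the lemma of Y.~Meyer used in \cite{Fefferman:ball}.

\begin{lemma}\label{lem:Meyer}
Let $\gamma$ be a gauge on $\R^d$, $d\geq3$. If a directional family has an $(A,C,\eps)$-example, then for some $0<R_0<\dots<R_N$ the operators $S_{R_r}-S_{R_0}$ on $\T^d$ have an $(A,C,2\eps)$-example.
\end{lemma}

\begin{proof}
Conditions (E1)--(E3) are preserved under multiplication from either side by unitary-valued functions, under linear changes of variables (which rescale $\kappa$), and under tensoring with the indicator of a unit cube. We apply such operations to the whole example in three steps. Each step increases $\eps$ in (E4) by as little as we like.

First, replace $F_{ij}$ by
\begin{equation*}
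  e(\beta_ix_1-\beta_i^2t)\,F_{ij}(x_1/R,x_2/R,t)\,e(\beta_j'x_2-\beta_j'^2t),
  \qquad\beta_i:=\tfrac12Rb_i,\quad\beta_j':=\tfrac12Rb_j'.
\end{equation*}
The scalar multiplier $1_{(\lambda_0,\lambda_r)}(\xi_1^2+\xi_2^2+\xi_3)$, acting on the new function, corresponds to \eqref{eq:directional} acting on the old one, with $(\xi_1^2+\xi_2^2)/R^2$ added to the argument. By dominated convergence, a large $R$ gives an example for these scalar multipliers.

Second, let $\xi^0$ be a point of $\{\gamma=1\}$ farthest from the origin. Then $\gamma(\xi)\geq|\xi|/|\xi^0|$, with equality at $\xi^0$. Hence the differential of $\gamma$ at $\xi^0$ vanishes on $(\xi^0)^\perp$, and its Hessian is positive definite there. For a suitable basis $\zeta_1,\dots,\zeta_{d-1}$ of $(\xi^0)^\perp$, we thus have
\begin{multline*}
  \gamma\Big((1+\delta^2\xi_3)\xi^0+\delta\xi_1\zeta_1+\delta\xi_2\zeta_2
  +\delta^2\sum_{i=4}^d\xi_i\zeta_{i-1}\Big)\\
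  =1+\delta^2(\xi_1^2+\xi_2^2+\xi_3)+o(\delta^2)
\end{multline*}
for each $\xi$, as $\delta\to0$. Tensor the example with $1_{[0,1]^{d-3}}$, and make this affine change of frequency variables. For small $\delta$, dominated convergence gives an example on $\R^d$ for the multipliers $m_r=1_{\{R_0<\gamma\leq R_r\}}$, where $R_r=1+\delta^2\lambda_r$.

Third, regard the compactly supported functions $F$ and $G_r:=ah_r$ as functions on $\R^d/\Lambda\Z^d$, with $\Lambda$ large. The $r$th term of (E4) becomes
\begin{equation*}
  \|G_r\|_{\HS}^2+\Lambda^{-d}\sum_{\xi\in\Lambda^{-1}\Z^d}m_r(\xi)
  \big(\|\hat F(\xi)-\hat G_r(\xi)\|_{\HS}^2-\|\hat G_r(\xi)\|_{\HS}^2\big).
\end{equation*}
The sum is a Riemann sum, so this converges to the corresponding term on $\R^d$ as $\Lambda\to\infty$. It remains to rescale the torus.
\end{proof}

By Lemmas~\ref{lem:fill} and~\ref{lem:Meyer}, Proposition~\ref{prop:finite} follows from the next statement, which is proved in the following three sections.

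\begin{proposition}\label{prop:directional}
There is an absolute constant $C$ such that, for arbitrarily large $A$ and every $\eps>0$, some directional family has an $(A,C,\eps)$-example.
\end{proposition}

\section{The matrices $E_y$}\label{sec:matrices}

We start from a version of Menshov's classical example in the theory of orthogonal series. For $\psi\in C^\infty(\T)$ and $r\in\Z$, write $\psi_r(s):=\sum_{\nu<r}\hat\psi(\nu)e(\nu s)$.

\begin{lemma}
For arbitrarily large $A$ there is $\psi\in C^\infty(\T)$ with
\begin{equation*}
  |\psi|=1,\qquad\sup_\nu|\hat\psi(\nu)|\leq\tfrac34,\qquad\sup_{r,s}|\psi_r(s)|=|\psi_0(0)|=A.
\end{equation*}
\end{lemma}

\begin{proof}
Approximate $\operatorname{sign}\sin2\pi s$ in $L^2$ by smooth unimodular functions. The Fourier coefficients of the limit are at most $2/\pi$ in modulus, and its part with negative frequencies is unbounded. So a good approximation has coefficients at most $3/4$, and $\sup_{r,s}|\psi_r(s)|$ as large as we please. When this supremum exceeds $1$ it is attained, since $\psi_r$ tends uniformly to $\psi$ or $0$ as $r\to\pm\infty$. A modulation and a translation move the maximum to $r=0$, $s=0$.
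\end{proof}

Fix such $A\geq1$ and $\psi$. Fix also an arc $J\subset\T$ on which $|\psi_0|\geq A/2$, an integer $L$ with $(1-|J|)^L<1/2$, and a Lipschitz function $\omega:\R\to[0,1]$, supported in $(0,1)$, with $(\int\omega)^L>3/4$. For an integer $n$, let $[n]:=\{0,\dots,n-1\}$ and
\begin{equation*}
  \omega_y:=\omega(y/n),\qquad
  c_\nu:=\frac1n\sum_{j\in[n]}\psi(j/n)e(-\nu j/n)=\sum_{k\in\Z}\hat\psi(\nu+kn).
\end{equation*}
Define the diagonal $n\times n$ matrices
\begin{equation*}
  D_y:=\omega_y\operatorname{diag}(c_{y-\lambda})_{\lambda\in[n]},\qquad
  D_{<r}(s):=\sum_{y<r}e(ys)D_y,\qquad D(s):=\sum_ye(ys)D_y.
\end{equation*}
Note that $D_y=0$ unless $y\in[n]$. Uniformly in $r$, $s$ and $\lambda$, we have as $n\to\infty$
\begin{equation}\label{eq:diagonal}
\begin{split}
  D_{<r}(s)_{\lambda\lambda}&=\omega_\lambda e(\lambda s)\psi_{r-\lambda}(s)+O(1/n),\\
  D(s)_{\lambda\lambda}&=\omega_\lambda e(\lambda s)\psi(s)+O(1/n).
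\end{split}
\end{equation}
Indeed, $\hat\psi(\nu)$ occurs in these sums with the factors $\omega_y$, where $y=\lambda+\nu-kn$. For $k=0$ the factor is $\omega_\lambda+O(|\nu|/n)$. It is non-zero for at most one $k\neq0$, and then it is $O(|\nu|/n)$, because $\omega_{\lambda-kn}=0$.

We now fix $n$ so large that the following three conditions hold. First,
\begin{equation}\label{eq:upper}
  \|D_y\|\leq\tfrac45,\qquad\|D(s)\|^L\leq2,\qquad\|D_{<r}(s)\|\leq2A.
\end{equation}
Second, whenever $1\leq m\leq L$, $s_m\in J$ and $s_{m+1},\dots,s_L\in\T$,
\begin{equation}\label{eq:lower}
  \Big(\frac1n\sum_y\omega_y\Big)^{m-1}\cdot
  \frac1n\sum_{\lambda\in[n]}|D_{<\lambda}(s_m)_{\lambda\lambda}|\cdot
  \prod_{l>m}\frac{\Tr|D(s_l)|}n\geq\frac A4.
\end{equation}
Third,
\begin{equation}\label{eq:times}
  \big|\{t\in\T:n^{L-l}t\in J\text{ for some }l=1,\dots,L\}\big|\geq\tfrac12.
\end{equation}
The first two are possible by \eqref{eq:diagonal} and the choice of $\psi$. The third is possible because the distribution of $(n^{L-1}t,\dots,nt,t)$ tends to the Haar measure of $\T^L$.

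The next lemma rewrites the $D_y$, up to a small error, as matrices with \emph{disjoint supports} whose entries are all of the same size, apart from the weights $\omega_y$. The proof is a matrix form of the measurement protocol of Beigi and K\"onig \cite{BeigiKonig}, which is based on the port-based teleportation of Ishizaka and Hiroshima \cite{IshizakaHiroshima}.

\begin{lemma}\label{lem:teleport}
For every $\eta>0$ there are finite sets $\cA,\cB$, a labelling $y:\cA\times\cB\to[n]$ which takes all values equally often, and a matrix $E$ with
\begin{equation*}
  |E_{\alpha\beta}|=|\cA|^{-1/2}\omega_{y(\alpha,\beta)},\qquad\alpha\in\cA,\ \beta\in\cB,
\end{equation*}
with the following property. Let $E_y$ be obtained from $E$ by keeping only the entries with label $y$. Then there are an isometry $W:\C^n\otimes\C^{|\cB|/n}\to\C^{\cA}$ and a unitary $V:\C^n\otimes\C^{|\cB|/n}\to\C^{\cB}$ such that
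\begin{equation*}
  \|E_y-W(D_y\otimes I)V^*\|_{\HS}^2\leq\eta|\cB|,\qquad y\in[n].
\end{equation*}
\end{lemma}

\begin{proof}
Because $|\psi|=1$, the vectors
\begin{equation*}
  \phi_{k,y}(j):=n^{-1/2}\psi\Big(\frac{j-k}n\Big)e\Big(-y\,\frac{j-k}n\Big),\qquad y\in[n],
\end{equation*}
form an orthonormal basis of $\C^n$ for each $k\in[n]$. Let $C_y$ be the matrix whose $k$th column is $n^{-1/2}\phi_{k,y}$. It is a circulant, with eigenvalue $c_{y-\lambda}$ on the vector $(e(-\lambda j/n))_j$. Thus one unitary conjugates every $\omega_yC_y$ to $D_y$, and it suffices to prove the lemma with $\omega_yC_y$ in place of $D_y$.

Let $K\geq n^2$, and number the factors of $(\C^n)^{\otimes(K+1)}$ by $0,\dots,K$. For $1\leq i\leq K$, define
\begin{equation*}
  T_i(f_0\otimes\dots\otimes f_K):=\Big(\sum_jf_0(j)f_i(j)\Big)\bigotimes_{l\neq0,i}f_l,
  \qquad Uf:=\sqrt{n/K}\,(T_if)_{i=1}^K.
\end{equation*}
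Then $U$ maps into $\C^{\cA}$, where $\cA:=\{1,\dots,K\}\times[n]^{K-1}$. We have $T_i^*T_i=nP_i$, where $P_i$ projects the factors $0$ and $i$ onto the span of $\sum_j\mathbf e_j\otimes\mathbf e_j$. The partial trace of $P_i$ over the factor $i$ is $n^{-1}I$. So the normalised trace of $P_i$ is $n^{-2}$, and that of $P_iP_{i'}$ is $n^{-4}$ for $i\neq i'$. Since $U^*U=(n^2/K)\sum_iP_i$, it follows that
\begin{equation*}
  \|U^*U-I\|_{\HS}^2=\frac{n^2-1}K\,n^{K+1}.
\end{equation*}
As $|\cA|\geq n^{K+1}$, we can write $U=W|U|$ with an isometry $W$, and then $\|U-W\|_{\HS}\leq\|U^*U-I\|_{\HS}$.

Let $\cB:=[n]^{K+1}$, and let $V^*$ be the unitary whose column with index $\beta=(k,y_1,\dots,y_K)$ is $\mathbf e_k\otimes\overline{\phi_{k,y_1}}\otimes\dots\otimes\overline{\phi_{k,y_K}}$. The entry of $E_y:=\omega_yU(C_y\otimes I)V^*$ in this column and in the row $\alpha=(i,(j_l)_{l\neq i})$ equals
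\begin{equation*}
  \omega_yK^{-1/2}\,1_{\{y=y_i\}}\prod_{l\neq i}\overline{\phi_{k,y_l}(j_l)}.
\end{equation*}
So $E:=\sum_yE_y$ has the required form, with $y(\alpha,\beta):=y_i$. As $\|C_y\|\leq1$, the error bound holds once $K\geq n^2/\eta$.
\end{proof}

\section{The tubes $u_j$}

A \emph{line} will mean a real affine function of $t$. We need families of tubes, indexed by $j$, whose cross-sections at time $t$ nearly coincide or are nearly disjoint according to a prescribed partition of the indices. This is in the spirit of Falconer's sets with prescribed projections \cite{Falconer}, but we have to control the densities too. The weights in the following statement serve to cut off the places where too many tubes meet.

\begin{proposition}\label{prop:tubes}
There is an absolute constant $C_0$ with the following property. Let $\cP_1,\dots,\cP_L$ be successively finer partitions of a finite set $\cJ$, let $m:[0,1]\to\{1,\dots,L\}$ be a step function, and let $\eps,\Lambda>0$. Let $H_1,\dots,H_L$ be sufficiently large, depending only on $|\cJ|$ and $\eps$. Then there are $M\geq1$, $\delta>0$, lines $\ell_{jk}$ and weights $w_{jk}:[0,1]\to[0,3]$ for which the vectors
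\begin{equation*}
  u_j(x,t):=\Big(\frac{1_{[0,\delta]}(x-\ell_{jk}(t))}{\sqrt{M\delta}}\Big)_{k=1}^M,\qquad
  \tilde u_j(x,t):=\big(w_{jk}(t)u_{jk}(x,t)\big)_{k=1}^M,\qquad j\in\cJ,
\end{equation*}
behave as follows. For each $t$ there are pairwise disjoint sets $Z_P(t)\subset[-1,2]$, $P\in\cP_{m(t)}$, with $|Z_P(t)|\leq3/H_{m(t)}$, and functions $\rho_P(\cdot,t)\geq0$, supported on $Z_P(t)$ and of integral at most $1$. These are bounded and jointly measurable. With $P$ denoting the class of $j$ in $\cP_{m(t)}$, they satisfy:
\begin{itemize}
\item[(a)] $\int_0^1\int_\R\big(|u_j|-\sqrt{\rho_P}\big)^2\ud x\ud t\leq\eps$ for all $j$.
\item[(b)] $\int_0^1\int_\R\big(|\tilde u_j|-C_0H_{m(t)}^{1/2}1_{Z_P(t)}\big)_+^2\ud x\ud t\leq\eps$ for all $j$.
\item[(c)] For $t$ outside a set of measure $1/4$, all classes $P\in\cP_{m(t)}$ satisfy $\int_\R\min(\rho_P,H_{m(t)})\ud x\geq1/C_0$.
\item[(d)] If $j$ and $j'$ lie in different classes of $\cP_1$, then
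\begin{equation*}
  \frac1{M^2}\sum_{k,k'}\int_{-\Lambda}^\Lambda
  \Big|\int_0^1\big(w_{jk}(t)w_{j'k'}(t)-1\big)e(-\xi t)\ud t\Big|^2\ud\xi\leq\eps.
\end{equation*}
\end{itemize}
\end{proposition}

The building block is the Perron tree, in the form analysed by Keich \cite{Keich}. Part (ii) below is C\'ordoba's $L^2$ estimate \cite{Cordoba}. The point of (iii) is that the tubes are compressed only during the chosen time interval.

\begin{lemma}\label{lem:Perron}
For every compact interval $I$ and every integer $\nu\geq1$, there is a random line $\chi$ with bounded coefficients such that $\chi(t)$ has a density $\pi^t$, bounded uniformly in $t$, and
\begin{itemize}
\item[(i)] $|\operatorname{supp}\pi^t|\leq3/\nu$ for $t\in I$;
\item[(ii)] $|I|^{-1}\int_I\|\pi^t\|_2^2\ud t\leq C_1\nu$, where $C_1\geq1$ is absolute;
\item[(iii)] for each compact set $I'$ disjoint from $I$, the integral $\int_{I'}\|\pi^t\|_2^2\ud t$ is bounded independently of $\nu$.
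\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $I=[0,1]$. Put $t_l:=\min(l/\nu,1)$, $\delta:=2^{-\nu}/\nu$, and
\begin{equation*}
  \chi(t):=\delta\epsilon_0+\sum_{l\geq1}\epsilon_l2^{-l}(t-t_l),
\end{equation*}
where the $\epsilon_l$ are independent, $\epsilon_0$ is uniform on $[0,1]$, and the others are uniform on $\{0,1\}$. Let $k/\nu\leq t\leq(k+1)/\nu$, where $0\leq k<\nu$. Then $|t-t_l|\leq(l-k)/\nu$ for $l>k$. So for each choice of $\epsilon_1,\dots,\epsilon_k$, the value $\chi(t)$ lies in an interval of length $3\cdot2^{-k}/\nu$. This proves (i).

Let $\Delta(t)$ be the difference of two independent copies of the sum over $l\geq1$, and let $b$ be its slope. The density of $b$ is $(1-|b|)_+$. We have $\|\pi^t\|_2^2\leq\delta^{-1}\prob(|\Delta(t)|\leq\delta)$, and the set of $t$ with $|\Delta(t)|\leq\delta$ has length $2\delta/|b|$. Hence the integral in (ii) is at most $\Exp\min(2/|b|,1/\delta)\lesssim\nu$.

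For (iii), let $\eta$ be the distance from $I'$ to $I$, and let $l$ be the first index at which the two copies differ. If $l\geq\nu$, then $\Delta(t)=b(t-1)$. For $t\in I'$, the condition $|\Delta(t)|\leq\delta$ then forces $|b|\leq\delta/\eta$, so this case contributes at most $2|I'|/\eta$. If $l<\nu$, then $|\Delta(t)-b(t-t_l)|\leq2^{1-l}/\nu$, and the same condition forces $|b|\leq3\cdot2^{-l}/(\nu\eta)$. A given value of $l$ has probability $2^{-l}$, and conditionally on it, $2^l|b|$ has the triangular density on $[0,2]$. So this event contributes at most $2^lr$ to the density of $|b|$ at $r$, and at most
\begin{equation*}
  \int_0^{3\cdot2^{-l}/(\nu\eta)}\frac2r\,2^lr\ud r=\frac6{\nu\eta}
\end{equation*}
to the integral. The sum over $l<\nu$ is at most $6/\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tubes}]
Let $\eta\in(0,1)$ be small, depending on $|\cJ|$, $\eps$ and $\Lambda$. Choose disjoint compact intervals $I_1,\dots,I_q\subset[0,1]$, of length at most $\eta$, whose union $I$ has measure at least $1-\eta$, and such that $m$ has a constant value $m_i$ on $I_i$. Number them so that $m_1\leq\dots\leq m_q$, and put $m_{q+1}:=L$.

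\smallskip\noindent\emph{Weights.}
For $1\leq i\leq q$, let $\chi_i$ and $\pi_i^t$ be given by Lemma~\ref{lem:Perron} for the interval $I_i$ and an integer $\nu_i$ to be chosen. Let $\chi_0$ and $\chi_{q+1}$ be constant lines, uniformly distributed in $[0,1]$, so that $\pi_{q+1}^t=1_{[0,1]}$. By (ii), there is $I_i'\subset I_i$ with $|I_i'|=\frac9{10}|I_i|$ on which $\|\pi_i^t\|_2^2\leq10C_1\nu_i$. For $t\in I_i'$, the event $\pi_i^t(\chi_i(t))\leq20C_1\nu_i$ has a probability $p_i(t)\geq1/2$. Let $\mathsf w_i(\chi_i,t)$ be $\sqrt{10/9}/p_i(t)$ on this event, and zero if the event fails or $t\notin I_i'$. Then
\begin{equation}\label{eq:marks}
  0\leq\mathsf w_i\leq3,\qquad\int_{I_i}\big(\Exp\,\mathsf w_i(\chi_i,t)\big)^2\ud t=|I_i|.
\end{equation}

\smallskip\noindent\emph{The random construction.}
Let $r_i>0$ and integers $K_i$ be related by
\begin{equation*}
  K_ir_i=\nu_i/H_{m_i}\quad(1\leq i\leq q),\qquad K_{q+1}r_{q+1}=\nu_{q+1}.
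\end{equation*}
A \emph{history} of length $i$ is a tuple $(\chi_0,\dots,\chi_i)$ of values of our random lines. Its \emph{line} is $\ell=\chi_0+r_1\chi_1+\dots+r_i\chi_i$. Its \emph{weight} $w(t)$ is $\mathsf w_{i'}(\chi_{i'},t)$ on $I_{i'}$ for $1\leq i'\leq\min(i,q)$, and $1$ elsewhere.

We define random probability measures $\mu_{i,j}$ on the histories of length $i$. Let $\mu_{0,j}$ be the law of $\chi_0$. At stage $i\geq1$, the measure $\mu_{i-1,j}$ will be the same for all $j$ in a given class $P\in\cP_{m_i}$. Draw $K_i$ independent samples from it, independently for different $P$. For $j\in P$, let $\mu_{i,j}$ be the product of their empirical measure and the law of $\chi_i$. The construction can be continued, because the partitions become finer.

Let $\rho_{i,j}(\cdot,t)$ and $\tilde\rho_{i,j}(\cdot,t)$ be the densities of $\ell(t)$ under $\mu_{i,j}$ and under $w(t)^2\mu_{i,j}$. Take $M:=K_{q+1}$ and $\delta:=r_{q+1}$, and let $\ell_{jk},w_{jk}$ be the lines and weights of the samples drawn for the class of $j$ at the last stage. Then
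\begin{equation*}
  |u_j|^2=\rho_{q+1,j},\qquad|\tilde u_j|^2=\tilde\rho_{q+1,j}.
\end{equation*}

\smallskip\noindent\emph{Stage $i$ has almost no effect outside $I_i$.}
Let $t\in I\setminus I_i$, where $I_{q+1}:=\varnothing$. Given the earlier stages, $\rho_{i,j}(\cdot,t)$ is an average of $K_i$ independent translates of $r_i^{-1}\pi_i^t(\cdot/r_i)$. Its mean is the convolution of this function with $\rho_{i-1,j}(\cdot,t)$, and its variance in $L^2(\R)$ is at most $\|\pi_i^t\|_2^2/(K_ir_i)$. The same holds for $\tilde\rho_{i,j}$, with an extra factor $81$, since the weight at time $t$ does not change at this stage.

We choose the parameters in the order $i=1,\dots,q+1$. First take $\nu_i$ large. By (iii), or trivially when $i=q+1$, this makes the integral of the variance over $I\setminus I_i$ as small as we like. Then take $K_i$ large, and hence $r_i$ small, so that the convolution has a negligible effect and $r_i|\chi_i|\leq2^{-i}$ on $[0,1]$. All densities are then supported in $[-1,2]$. In this way we arrange that $\rho_{i,j}-\rho_{i-1,j}$ and $\tilde\rho_{i,j}-\tilde\rho_{i-1,j}$ have norm at most $\eta/(q+1)$ in $L^2(\prob\times\R\times(I\setminus I_i))$. Define $i(t)$ by $t\in I_{i(t)}$. By telescoping, each of
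\begin{equation}\label{eq:telescope}
  \rho_{q+1,j}-\rho_{i(t),j},\qquad\tilde\rho_{q+1,j}-\tilde\rho_{i(t),j},\qquad
  \rho_{i(t)-1,j}-1_{[0,1]}
\end{equation}
has norm at most $\eta$ in $L^2(\prob\times\R\times I)$.

\smallskip\noindent\emph{Stage $i$ separates the classes on $I_i$.}
Let $t\in I_i$, and write $H:=H_{m_i}$. A sample drawn at stage $i$, with line $\ell$, contributes to $\rho_{i,j}(\cdot,t)$ the function
\begin{equation}\label{eq:block}
  \frac H{\nu_i}\,\pi_i^t\Big(\frac{x-\ell(t)}{r_i}\Big).
\end{equation}
Call its support a \emph{block}. By (i), a block has measure at most $3/(K_iH)$. Let $Z_P(t)$ consist of the points which lie in a block drawn for $P$, and in no other block drawn for any class. These sets are disjoint, and of measure at most $3/H$. For $j\in P$, put
\begin{equation*}
  \rho_P:=\rho_{i,j}1_{Z_P(t)},\qquad o_j(t):=\int_{\R\setminus Z_P(t)}\rho_{i,j}\ud x.
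\end{equation*}
For $t\notin I$, put $Z_P(t):=\varnothing$ and $\rho_P:=0$.

Condition on the earlier stages and on all but one of the samples of stage $i$. The other blocks cover a set of measure at most $3|\cJ|/H$. The expected fraction of the mass of the remaining function \eqref{eq:block} that falls into this set is at most $\|\rho_{i-1,j}(\cdot,t)\|_2(3|\cJ|/H)^{1/2}$. By the third bound in \eqref{eq:telescope},
\begin{equation}\label{eq:overlap}
  \Exp\int_Io_j(t)\ud t\leq2\big(3|\cJ|/\min_mH_m\big)^{1/2},
\end{equation}
which is small by assumption.

\smallskip\noindent\emph{Verification of (a)--(d).}
Since $(\sqrt x-\sqrt y)^2\leq|x-y|$, the left side of (a) has small expectation, by \eqref{eq:telescope} and \eqref{eq:overlap}; the times outside $I$ contribute at most $\eta$. The same argument applies to (b), because for $t\in I_i$ we have $\tilde\rho_{i,j}\leq180C_1H$ on $Z_P(t)$, and $\tilde\rho_{i,j}\leq9\rho_{i,j}$ everywhere. For $t\in I_i'$, formula \eqref{eq:block} gives
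\begin{equation*}
  \int\min(\rho_P,H)\ud x\geq\int\min(\pi_i^t,\nu_i)\ud x-o_j(t)\geq\frac1{40C_1}-o_j(t).
\end{equation*}
This implies (c) as soon as $\sum_j\int_Io_j$ and $\eta$ are small.

Finally, let $j,j'$ be as in (d). Their samples are conditionally independent at every stage. By induction, $\Exp(\mu_{i,j}\otimes\mu_{i,j'})$ is the law of two histories all of whose coordinates are independent, with the laws of $\chi_0,\dots,\chi_i$. Hence, for fixed $k,k'$, the variables $\Delta_i:=\int_{I_i}(w_{jk}w_{j'k'}-1)\ud t$ are independent. They have mean zero by \eqref{eq:marks}, and $|\Delta_i|\leq8|I_i|$. For $|\xi|\leq\Lambda$ and fixed points $t_i\in I_i$, the inner integral in (d) equals $\sum_ie(-\xi t_i)\Delta_i+O((1+\Lambda)\eta)$. The left side of (d) therefore has expectation $\lesssim\Lambda(\eta+(1+\Lambda)^2\eta^2)$.

At most $O(|\cJ|^2)$ non-negative random quantities have to be small. By Chebyshev's inequality, some realisation satisfies all the requirements.
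\end{proof}

\section{The function $F$}

We now prove Proposition~\ref{prop:directional}. Keep $A,J,L,n$ from Section~\ref{sec:matrices}, and put $N:=n^L$. Given $\eps>0$, let $\eta>0$ be small and $\sigma$ a large integer, both depending on $N$, $L$ and $\eps$. Take $\cA,\cB,E$ from Lemma~\ref{lem:teleport}. For $\alpha\in\cA^L$, $\beta\in\cB^L$ and $1\leq r\leq N$, define
\begin{equation*}
  \mathbf y(\alpha,\beta):=\sum_{l=1}^Ly(\alpha_l,\beta_l)n^{L-l},\qquad
  \mathbf E_r(t)_{\alpha\beta}:=1_{\{\mathbf y(\alpha,\beta)<r\}}\,
  e\big(\sigma\mathbf y(\alpha,\beta)t\big)\prod_{l=1}^LE_{\alpha_l\beta_l}.
\end{equation*}
The moduli of these entries do not depend on $t$, and $\|\mathbf E_r(t)\|_{\HS}^2\leq|\cB|^L$.

Let $s_l(t):=\sigma n^{L-l}t\in\T$. Let $m(t)$ be the least $l$ with $s_l(t)\in J$, and $m(t):=1$ if there is none. By \eqref{eq:times},
\begin{equation}\label{eq:good}
  |\{t\in[0,1]:s_{m(t)}(t)\in J\}|\geq\tfrac12.
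\end{equation}
Let $\cJ$ be the disjoint union of $\cA^L$ and $\cB^L$. Two indices belong to the same class of $\cP_m$ if they lie in the same one of these two sets and agree in their first $m-1$ coordinates. Apply Proposition~\ref{prop:tubes} with $\eta$ in place of $\eps$, with $\Lambda:=\sigma N$, and with
\begin{equation*}
  H_m:=H|\cA|^{(m-1)/2}
\end{equation*}
for a sufficiently large $H$. Put $\kappa:=|\cB|^L/H^2$.

Consider the matrix functions, with rows indexed by $(\alpha,k)$ and columns by $(\beta,k')$, which vanish for $t\notin[0,1]$ and otherwise have the $M\times M$ blocks
\begin{equation*}
\begin{split}
  F^0_{\alpha\beta}&:=H^{-1}\,\tilde u_\alpha(x_1,t)\,\mathbf E_N(t)_{\alpha\beta}\,\tilde u_\beta(x_2,t)^{\mathsf T},\\
  (G_r^0)_{\alpha\beta}&:=H^{-1}\,u_\alpha(x_1,t)\,\mathbf E_r(t)_{\alpha\beta}\,u_\beta(x_2,t)^{\mathsf T}.
\end{split}
\end{equation*}
Let $(\Pi_r)$ be the directional family with $\lambda_r:=\sigma(r-\frac12)$, in which the row $(\alpha,k)$ carries the slope of $\ell_{\alpha k}$ and the column $(\beta,k')$ the slope of $\ell_{\beta k'}$.

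\begin{lemma}\label{lem:frequency}
For each $r$, we have $\|\Pi_rF^0-G_r^0\|_{\HS}^2\lesssim(\eta+1/\sigma)\kappa$.
\end{lemma}

\begin{proof}
Fix an entry, with slopes $b,b'$, weights $w,w'$ and label $\mathbf y$. Apart from the constant $H^{-1}\prod E_{\alpha_l\beta_l}$, this entry of $F^0$ is
\begin{equation*}
  \varphi(x_1-bt)\,\varphi'(x_2-b't)\,e(\sigma\mathbf yt)\,(ww'1_{[0,1]})(t),
\end{equation*}
where $\varphi,\varphi'$ are unit vectors in $L^2(\R)$. Its Fourier transform is
\begin{equation*}
  \hat\varphi(\xi_1)\,\hat\varphi'(\xi_2)\,(ww'1_{[0,1]})^{\wedge}(\xi),\qquad
  \xi:=b\xi_1+b'\xi_2+\xi_3-\sigma\mathbf y.
\end{equation*}
The operator $\Pi_r$ restricts $\xi$ to a subinterval of $[-\Lambda,\Lambda]$. This subinterval contains $(-\sigma/2,\sigma/2)$ if $\mathbf y<r$, and is disjoint from it otherwise. By (d), replacing $ww'$ by $1$ costs at most $\eta$ in squared norm, on average over $k,k'$. Replacing the restriction by the factor $1_{\{\mathbf y<r\}}$ then costs at most $\int_{|\xi|\geq\sigma/2}|\hat1_{[0,1]}|^2\lesssim1/\sigma$, and it produces the entry of $G_r^0$. Each entry also carries the factor $M^{-1}$ from the normalisation of the vectors $u_j$, so that the sum over $k,k'$ is the average just mentioned. Summing over $\alpha,\beta$ gives the claim.
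\end{proof}

Next we modify $F^0$ and $G_r^0$ in two steps, and call the results $F$ and $G_r$. Write $m=m(t)$ throughout.

First, for $j\in P\in\cP_m$, replace $u_j$ by $\sqrt{\rho_P}\,u_j/|u_j|$, where $u_j/|u_j|$ is any unit vector if $u_j=0$. Also shorten $\tilde u_j$, where necessary, to the length $C_0H_m^{1/2}1_{Z_P(t)}$. For each $t$, all these vector functions have norm at most $3$ in $L^2(\R)$. So by (a) and (b), this step changes each of our matrix functions by $\lesssim\eta\kappa$ in squared norm.

Second, observe that $\mathbf E_r(t)$ is a sum of at most $N$ products $\bigotimes_le(y_ls_l)E_{y_l}$. In the factors with $l\geq m$, replace $E_y$ by $W(D_y\otimes I)V^*$. Both have Hilbert--Schmidt norm at most $|\cB|^{1/2}$. By Lemma~\ref{lem:teleport}, this step costs $\lesssim N^2L^2\eta\kappa$ in squared norm.

The $\Pi_r$ are contractions. So for suitable $\eta$ and $\sigma$, Lemma~\ref{lem:frequency} gives
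\begin{equation}\label{eq:E4}
  \sum_{r=1}^N\|\Pi_rF-G_r\|_{\HS}^2\leq\eps\kappa.
\end{equation}

The new functions have a simple pointwise form. They vanish unless $x_1\in Z_P(t)$ and $x_2\in Z_Q(t)$ for some classes $P\subset\cA^L$ and $Q\subset\cB^L$ of $\cP_m$. These classes are then unique, and only the $P\times Q$ block survives. On this block the labels $y_l=y(\alpha_l,\beta_l)$ with $l<m$ are constant. Put
\begin{equation*}
  \omega_{PQ}:=\prod_{l<m}\omega_{y_l},\qquad
  \mathbf y_{PQ}:=\sum_{l<m}y_ln^{L-l},\qquad
  \mathsf b:=\frac{\sqrt{\rho_P(x_1,t)\rho_Q(x_2,t)}}{H_m}.
\end{equation*}
The first $m-1$ tensor factors contribute a scalar of modulus $\omega_{PQ}H/H_m$. Therefore
\begin{equation}\label{eq:form}
  G_r=\mathsf b\,\omega_{PQ}\;\mathcal U\,(\mathbf D_{r-\mathbf y_{PQ}}\otimes I)\,\mathcal V^*,
\end{equation}
where $\mathcal U,\mathcal V$ are isometries, independent of $r$, defined on a space of dimension $|\cB|^{L-m+1}$, and
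\begin{equation*}
  \mathbf D_k:=\sum_{\substack{y_m,\dots,y_L\in[n]\\ \sum_{l\geq m}y_ln^{L-l}<k}}\ \bigotimes_{l=m}^Le(y_ls_l)D_{y_l}.
\end{equation*}
At such points we set $a:=\max(\mathsf b,1)$ and $\mathsf r:=2|\cB|^{L-m+1}$, and elsewhere $a:=1$ and $\mathsf r:=0$. With $h_r:=G_r/a$, condition (E4) is exactly \eqref{eq:E4}.

For $1\leq\lambda<n$ and $r=\mathbf y_{PQ}+\lambda n^{L-m}$, the diagonal matrix in \eqref{eq:form} is
\begin{equation}\label{eq:witness}
  D_{<\lambda}(s_m)\otimes D(s_{m+1})\otimes\dots\otimes D(s_L).
\end{equation}
Keep only the $\lambda$th diagonal entry of the first factor, and let $v_r$ be the partial isometry in the polar decomposition of the resulting part of $G_r$. Put $v_r:=0$ in all other cases. Different values of $\lambda$ give orthogonal $v_r$. It remains to check the three other conditions.

\smallskip\noindent\emph{Condition (E1).}
We have $\mathbf D_k=0$ for $k\leq0$. For $k\geq n^{L-m+1}$ we have $\mathbf D_k=\bigotimes_{l\geq m}D(s_l)$, which has norm at most $2$. In the remaining case write $k=\sum_{l\geq m}k_ln^{L-l}$ with $k_l\in[n]$. Sorting the terms by the first digit at which they differ from $k$, we get
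\begin{equation*}
  \mathbf D_k=\sum_{l=m}^L\Big(\bigotimes_{m\leq i<l}e(k_is_i)D_{k_i}\Big)
  \otimes D_{<k_l}(s_l)\otimes\Big(\bigotimes_{i>l}D(s_i)\Big).
\end{equation*}
By \eqref{eq:upper}, $\|\mathbf D_k\|\leq4A\sum_{i\geq0}(4/5)^i=20A$. Thus $\|h_r\|\leq20A$. The shortened vectors $\tilde u_j$ have length at most $C_0H_m^{1/2}$, and so
\begin{equation*}
  \|F\|\leq H^{-1}\cdot C_0^2H_m\cdot\frac H{H_m}\cdot2=2C_0^2.
\end{equation*}

\smallskip\noindent\emph{Condition (E2).}
The ranges of all $h_r$ and $v_r$ lie in the range of $\mathcal U$, those of their adjoints lie in the range of $\mathcal V$, and $F$ has rank at most $|\cB|^{L-m+1}$. This gives the dimension bound. There are $(|\cA||\cB|)^{m-1}$ pairs $(P,Q)$, and by the choice of $H_m$,
\begin{equation}\label{eq:count}
  (|\cA||\cB|)^{m-1}\cdot|\cB|^{L-m+1}H_m^{-2}=\kappa\qquad\text{for every }m.
\end{equation}
The integral of $a^2\leq1+\mathsf b^2$ over $Z_P(t)\times Z_Q(t)$ is at most $10/H_m^2$. Hence $\int a^2\mathsf r\leq20\kappa$.

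\smallskip\noindent\emph{Condition (E3).}
By \eqref{eq:form} and \eqref{eq:witness},
\begin{equation*}
  \sum_r\Tr(v_r^*h_r)=\min(\mathsf b,1)\,\omega_{PQ}\,|\cB|^{L-m+1}\cdot
  \frac1n\sum_\lambda|D_{<\lambda}(s_m)_{\lambda\lambda}|\cdot\prod_{l>m}\frac{\Tr|D(s_l)|}n.
\end{equation*}
This is non-negative everywhere. By \eqref{eq:good}, there is a set of $t$ of measure at least $1/4$ on which $s_m\in J$ and the estimate in (c) holds. For such $t$,
\begin{equation*}
  \iint\min(\mathsf b,1)\ud x_1\ud x_2
  \geq\frac1{H_m^2}\int\min(\rho_P,H_m)\ud x_1\int\min(\rho_Q,H_m)\ud x_2
  \geq\frac1{C_0^2H_m^2},
\end{equation*}
where the first integral is over $Z_P(t)\times Z_Q(t)$. The labels are equidistributed, so the average of $\omega_{PQ}$ over all pairs is $(n^{-1}\sum_y\omega_y)^{m-1}$. Using \eqref{eq:lower} and \eqref{eq:count}, we conclude that
\begin{equation*}
  \sum_r\int\Tr(v_r^*h_r)\geq\frac{A\kappa}{16C_0^2}.
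\end{equation*}
This proves Proposition~\ref{prop:directional}, and with it Proposition~\ref{prop:finite} and Theorem~\ref{thm:main}.

\section{An extension to quantum tori}

Let $\theta$ be a real antisymmetric $d\times d$ matrix. The quantum torus $C(\T^d_\theta)$ is the universal $C^*$-algebra generated by unitaries $U_1,\dots,U_d$ with $U_kU_l=e(\theta_{kl})U_lU_k$. Write $U^m:=U_1^{m_1}\cdots U_d^{m_d}$. The trace given by $\tau(U^m)=1_{\{m=0\}}$ defines a tracial algebra $L^\infty(\T^d_\theta)$; see \cite{CXY}. The partial sums are
\begin{equation*}
  S_Rf:=\sum_{\gamma(m)\leq R}\hat f(m)U^m,\qquad\hat f(m):=\tau\big((U^m)^*f\big).
\end{equation*}

\begin{corollary}\label{cor:torus}
Let $d\geq3$, let $\gamma$ be a gauge, and suppose that some entry of $\theta$ is irrational. Then there is $f\in C(\T^d_\theta)$ which satisfies \eqref{eq:main} for every non-zero projection $p\in L^\infty(\T^d_\theta)$.
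\end{corollary}

When all entries are rational, the algebra consists of matrix functions of a fixed size, and an example there would give a scalar one. In the irrational case the algebra supplies its own matrix coefficients, an idea that Ricard \cite{Ricard} used for Fourier multipliers.

\begin{proof}
The algebra $\cN:=L^\infty(\T^d_\theta)$ is injective, being a twisted group algebra of $\Z^d$. It is of type $\mathrm{II}_1$, because two of the generators generate a $\mathrm{II}_1$ factor. By Connes' theorem \cite{Connes}, it is the tensor product of its centre with $\cR$. Hence for every $D$ there are unital embeddings $\iota_j:M_D\to\cN$ such that, for all $a\in M_D$ and $b\in\cN$,
\begin{equation*}
  \|\iota_j(a)b-b\,\iota_j(a)\|_2\to0,\qquad\tau(\iota_j(a)b)\to\tau(a)\tau(b).
\end{equation*}
Fix a sequence $p_1,p_2,\dots$ of non-zero projections which is $L^2$-dense among all projections of $\cN$.

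For a given $\nu$, take $D$, $g$ and $R_r$ from Proposition~\ref{prop:finite}, with $A\geq4^\nu$ and $\eps=1/\nu$. By increasing the radii slightly, we may assume that none of them is a value of $\gamma$ on $\Z^d$. Approximate the images under $\iota_j$ of the matrix units, within $1/j$ in $L^2$, by polynomials of degree at most $d_j$, where $d_j\geq j$. By Weyl's theorem on polynomial recurrence, there is an integer $q_j\geq jd_j$ such that all entries of $q_j\theta$ and $q_j^2\theta$ are within $1/(jd_j)$ of integers. Then
\begin{equation*}
  a\,e(m\cdot x)\mapsto\big(\iota_j(a)U^{q_jm}\big)_j
\end{equation*}
is a trace-preserving $*$-homomorphism into a tracial ultrapower of $\cN$. It extends to an embedding of $L^\infty(\T^d;M_D)$. The image $\cN_0$ commutes with $\cN$, and $\tau(ab)=\tau(a)\tau(b)$ for $a\in\cN_0$ and $b\in\cN$.

By Kaplansky's density theorem, the image of $g$ is represented by polynomials $f_j\in C(\T_\theta^d)$ with $\|f_j\|\leq1$. The partial sums are contractions on $L^2$, and $d_j=o(q_j)$. So $(S_{q_jR_r}f_j)_j$ represents the image of $S_{R_r}g$. Moreover, $\hat f_j(m)\to0$ along the ultrafilter for each fixed $m\neq0$.

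We claim that for all $j$ in a set of the ultrafilter, the following holds: if $i\leq\nu$ and a projection $p\in\cN$ satisfies $\|p-p_i\|_2^2+1/\nu\leq c\,\tau(p_i)^4$, then
\begin{equation}\label{eq:torus}
  \max_r\big\|p\,(S_{q_jR_r}f_j-S_{q_jR_0}f_j)\,p\big\|\geq\tfrac12 4^\nu\tau(p_i)-2.
\end{equation}
Otherwise there would be a fixed $i$ and a sequence of offending projections, and this sequence would define a projection in the ultrapower that contradicts Lemma~\ref{lem:projection}.

For $\nu=1,2,\dots$ in turn, let $f^{(\nu)}$ be such an $f_j$, with two further properties. The radius $q_jR_0$ exceeds the values of $\gamma$ at the frequencies of $f^{(1)},\dots,f^{(\nu-1)}$. Also $\sum|\hat f_j(m)|\leq1$, where the sum is over the non-zero $m$ for which $\gamma(m)$ does not exceed the largest radius used at the earlier steps. Put $f:=\sum_\nu2^{-\nu}f^{(\nu)}$. At the radii of step $\nu$, the differences of the partial sums of $f$ then agree with those of $2^{-\nu}f^{(\nu)}$, up to an error of norm at most $1$.

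Given $p\neq0$, choose $i$ with $\|p-p_i\|_2^2<c\,\tau(p_i)^4$. Then \eqref{eq:torus} applies for all large $\nu$, and \eqref{eq:main} follows.
\end{proof}

\end{document}
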